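\documentclass[12pt,a4paper]{amsart}
\usepackage[english]{babel}
\usepackage[margin=2cm]{geometry}
\usepackage{amssymb,mathtools,mathrsfs}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{defi}{Definition}[section]
\newtheorem*{notation}{Notation}
\theoremstyle{plain}
\newtheorem{teo}[defi]{Theorem}
\newtheorem{lem}[defi]{Lemma}
\newtheorem{pro}[defi]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\ve}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\ceq}{\coloneqq}
\newcommand{\hau}{\mathcal{H}}
\newcommand{\fS}{\mathscr{S}}
\newcommand{\fN}{\mathcal{N}}
\newcommand{\fF}{\mathcal{F}}
\newcommand{\fW}{\mathcal{W}}
\newcommand{\tilt}{\mathbf{e}}
\newcommand{\res}{\mathbin{\llcorner}}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\osc}{osc}

\title[Density and rectifiability in normed spaces]{Unit density and rectifiability of codimension one sets in normed spaces}
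\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, for an arbitrary norm on $\R^{n+1}$, a set of finite $n$-dimensional Hausdorff measure is rectifiable if and only if it has density one almost everywhere. It is enough that the lower density is close to one, with a threshold depending only on $n$. No smoothness or strict convexity of the norm is required.
\end{abstract}

\maketitle

\section{Introduction}

Rectifiable subsets of Euclidean space can be recognized from the measure they give to small balls. Let $\hau^n$ be the Hausdorff measure built from the gauge $(\operatorname{diam})^n$. A Borel set $E$ with $\hau^n(E)<\infty$ is $n$-rectifiable if and only if
\begin{equation}\label{eq_density}
\lim_{r\to0}\frac{\hau^n(E\cap B(x,r))}{(2r)^n}=1\qquad\text{for }\hau^n\text{-a.e. }x\in E.
\end{equation}
The sufficiency of \eqref{eq_density} is due to Besicovitch \cite{bes} for $1$-sets in the plane, to Marstrand \cite{mar} for $2$-sets in $\R^3$, and to Mattila \cite{mat75} in general. Preiss \cite{pre} later showed that a lower density close to one suffices.

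Both properties make sense in a metric space, and Kirchheim \cite{kir} proved that rectifiability always implies \eqref{eq_density}. For $n=1$ the converse was established by Preiss and Ti\v{s}er \cite{pt}. For $n\geq2$ it is a long-standing problem, already in finite-dimensional normed spaces; see \cite{jm} and \cite[Chapter 7]{mat23}. Wilson \cite{wil} solved it for strictly convex norms by extending the argument of Marstrand and Mattila, which rests on an approximate symmetry of $E$ about its own points. That symmetry is lost when the unit sphere contains segments. Lorent studied polyhedral norms in \cite{lor03,lor07} and proved, in particular, that locally $2$-uniform measures in $\ell^3_\infty$ are rectifiable. Let us also mention the work of Julia and Merlo \cite{jm} on certain distances in homogeneous groups, and that of Del Nin and Merlo \cite{dm} on Marstrand's theorem for planar norms.

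Our main result settles the problem in codimension one, for every norm.

\begin{teo}\label{teo_introsets}
For every $n\geq1$ there exists $\ve_n>0$ with the following property. Let $X$ be a normed space of dimension $n+1$ and $E\subset X$ be a Borel set with $\hau^n(E)<\infty$. Then the following are equivalent:
\begin{enumerate}
\item[(i)] $E$ is $n$-rectifiable;
\item[(ii)] $E$ satisfies \eqref{eq_density};
\item[(iii)] $\liminf_{r\to0}(2r)^{-n}\hau^n(E\cap B(x,r))\geq1-\ve_n$ for $\hau^n$-a.e.\ $x\in E$.
\end{enumerate}
\end{teo}

Together with \cite{pt}, this gives a complete answer for sets of integer dimension in normed spaces of dimension at most three. We do not treat higher codimension, and the constant $\ve_n$ is not explicit.

The proof uses a single feature of Hausdorff measure: asymptotically, no small ball containing a typical point has measure larger than $(2r)^n$, wherever its center lies. For a Radon measure $\mu$ we therefore set
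\[
\Theta_*(\mu,x)\ceq\liminf_{r\to0}\frac{\mu(B(x,r))}{r^n},\qquad
\Theta^\sharp(\mu,x)\ceq\limsup_{r\to0}\sup_{z\in B(x,r)}\frac{\mu(B(z,r))}{r^n},
\]
and we deduce Theorem \ref{teo_introsets} from the next statement.

\begin{teo}\label{teo_intromeas}
For every $n\geq1$ there exists $\ve_n\in(0,1)$ with the following property. If $\mu$ is a Radon measure on a normed space of dimension $n+1$ and
\begin{equation}\label{eq_hyp}
0<(1-\ve_n)\,\Theta^\sharp(\mu,x)\leq\Theta_*(\mu,x)<\infty\qquad\text{for }\mu\text{-a.e. }x,
\end{equation}
then $\mu$ is $n$-rectifiable.
\end{teo}

Let us describe the argument. A sequence of counterexamples produces a family of blow-ups for which the mass of a ball is largest when its center lies on the support. We call such measures \emph{saturated} (Definition \ref{def_sat}). They need not be flat: in $\ell_\infty^{n+1}$, the graph of any $1$-Lipschitz function on $\ell_\infty^n$ carries one. We do not attempt to classify them. Instead, we find one hyperplane in the family and one projection onto it which is \emph{stable} (Definition \ref{def_stable}). Roughly speaking, this means that when a nearly flat blow-up is projected, any deficit of mass is negligible compared with the surplus.

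There are two cases. Suppose that the family contains a hyperplane on which the norm is non-differentiable on a set of positive measure. Then the projected mass increases to first order in the height, and stability follows by linearization (Proposition \ref{pro_singular}).

If there is no such hyperplane, we can differentiate the mass of a ball with respect to its center. This shows that every blow-up is a stationary rectifiable varifold for the Busemann area (Theorem \ref{teo_stat}). That area is convex in codimension one \cite{bus}, but it may be very degenerate, and we have no regularity theorem at our disposal. We use instead a comparison of the blow-up with its own translates, in the spirit of Kru\v{z}kov's doubling of variables \cite{kru}. It shows that the holes in the projection are negligible compared with the tilt (Proposition \ref{pro_holes}).

Finally, as in \cite{mar,mat75}, the contradiction comes from the small projections of purely unrectifiable sets. If a stable projection of the set is negligible, then a definite surplus of mass appears above almost every point of the hyperplane, at some scale. These surpluses add up to more mass than the set has.

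Section \ref{sec_prel} introduces saturated measures, the Busemann norm and stable projections. Section \ref{sec_sing} treats the first case, and Sections \ref{sec_stat} and \ref{sec_reg} treat the second. Theorems \ref{teo_introsets} and \ref{teo_intromeas} are proved in Section \ref{sec_main}.

\section{Notation and preliminary results}\label{sec_prel}

\begin{notation}
Throughout, $(X,\|\cdot\|)$ is a normed space of dimension $n+1$ with closed balls $B(x,r)$. We write $N'(x;u)$ for the one-sided derivative of the norm at $x$ in the direction $u$. A set is \emph{$n$-rectifiable} if it is covered, up to an $\hau^n$-null set, by countably many Lipschitz images of $\R^n$. A measure $\mu\ll\hau^n$ is $n$-rectifiable if it is concentrated on such a set. We put $\mu_{z,r}(A)\ceq r^{-n}\mu(z+rA)$, and we call \emph{tangents} of $\mu$ at $x$ the weak limits of $\mu_{x,r_j}$ as $r_j\to0$. The oscillation of a function $h$ on a set $A$ is denoted by $\osc(h,A)$.

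For a linear hyperplane $V$, $\mu_V$ is the Haar measure on $V$ with $\mu_V(B(0,1))=1$. Once $V$ is fixed we identify it with $\R^n$ so that $\mu_V$ becomes the Lebesgue measure, written $dy$ or $|\cdot|$. Open Euclidean discs in $V$ are denoted by $D(y,r)$, and $D_r\ceq D(0,r)$. We fix $\chi\in C_c^\infty(D_2)$ with $0\leq\chi\leq1$ and $\chi=1$ on $D_1$. Positive constants $c,C$ may change from line to line. They may depend on $X$ and on the chosen hyperplane and projections, but not on the measures.
\end{notation}

\begin{defi}\label{def_sat}
A nonzero Radon measure $\mu$ on $X$ is \emph{saturated} if
\[
\mu(B(z,r))\leq r^n\qquad\text{for every }z\in X,\ r>0,
\]
with equality whenever $z\in\spt\mu$. A \emph{blow-up family} is a nonempty family $\fS$ of saturated measures which is closed under the maps $\mu\mapsto\mu_{z,r}$ and under nonzero weak limits.
\end{defi}

We write $S$ for the support of a saturated measure $\mu$, and $S_k$ for that of $\mu_k$. Since $\mu$ is Ahlfors regular, it is comparable to $\hau^n\res S$. If the supports of a sequence of saturated measures meet a fixed ball, then a subsequence converges to a saturated measure, and the supports converge locally in the Hausdorff sense. By the layer-cake formula, every continuous non-increasing $f\geq0$ satisfies
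\begin{equation}\label{eq_max}
\int f(\|x-z\|)\,d\mu(x)\leq n\int_0^\infty f(t)t^{n-1}dt,\qquad\text{with equality if }z\in S.
\end{equation}

\begin{lem}\label{lem_plane}
Let $\mu$ be saturated and $V$ be a linear hyperplane. If $S\subset V$, then $\mu=\mu_V$. If $\mu$ is invariant under translations along $V$, then $\mu$ is a translate of $\mu_V$.
\end{lem}

\begin{proof}
In the first case $\mu\leq\mu_V$ by differentiation of measures, and the two measures agree on all balls centered at a point of $S$. In the second case assume $0\in S$ and write $\mu=\mu_V\otimes\lambda$ on $X\simeq V\times\R$. Letting $r\to0$ in $r^{-n}\mu(B(0,r))=1$ gives $\lambda(\{0\})=1$. Thus $\mu\geq\mu_V$, and we conclude in the same way.
\end{proof}

\begin{defi}
Fix $h\in X^*\setminus\{0\}$ and $V\ceq\ker h$. A saturated measure is \emph{$\delta$-flat} if $|h(x)|\leq\delta(1+\|x\|)$ for every $x\in S$.
\end{defi}

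If $\mu$ is $\delta$-flat, so is $\mu_{0,R}$ for $R\geq1$. A given linear projection onto $V$ is proper on $\{|h|\leq\delta(1+\|\cdot\|)\}$ once $\delta$ is small, and we always assume that $\delta$ is this small.

\begin{lem}\label{lem_flat}
There exist $\delta_0,C_0>0$ such that, if $0<\delta\leq\delta_0$ and $\mu$ is $\delta$-flat, then
\[
\dist(y,S)\leq C_0\delta(1+\|y\|)\qquad\text{for every }y\in V.
\]
In particular, $\delta$-flat measures converge to $\mu_V$ as $\delta\to0$.
\end{lem}

\begin{proof}
Otherwise there are $\delta_k$-flat measures $\mu_k$, with $\delta_k\to0$, and points $y_k\in V$ such that $d_k\ceq\dist(y_k,S_k)>k\delta_k(1+\|y_k\|)$. A subsequence of $(\mu_k)_{y_k,d_k}$ converges to a saturated measure whose support lies in $V$ and misses the origin. This contradicts Lemma \ref{lem_plane}, which also gives the last assertion.
\end{proof}

\begin{defi}
Fix a Lebesgue measure on $X$. For $\nu\in X^*\setminus\{0\}$ let $\lambda_\nu$ be the Haar measure on $\ker\nu$ for which the prism $A+[0,1]u$ has volume $\lambda_\nu(A)|\langle\nu,u\rangle|$. The \emph{Busemann norm} is
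\[
\theta(\nu)\ceq\lambda_\nu(B(0,1)\cap\ker\nu)^{-1},\qquad\theta(0)\ceq0.
\]
A \emph{unit normal} of a linear hyperplane $V$ is a functional $\nu$ with $\ker\nu=V$ and $\theta(\nu)=1$; then $\lambda_\nu=\mu_V$. We call $V$ \emph{regular} if the norm of $X$ is differentiable at $\mu_V$-almost every point, and \emph{singular} otherwise.
\end{defi}

Busemann's theorem \cite{bus} states that $\theta$ is a norm on $X^*$. We need a description of its derivative. Let $\nu$ be a unit normal of $V$ and $\langle\nu,m\rangle=1$. For $y\in V$ define $a(y)$ and $\kappa(y)$ by
\[
N'(y;\tau m)=a(y)\tau+\kappa(y)|\tau|,\qquad\tau\in\R.
\]
These functions are bounded and $0$-homogeneous, $a$ is odd, and $\kappa$ is even and non-negative. At a.e.\ $y\in V$ the restriction of the norm to $V$ is differentiable, so all subgradients at $y$ agree on $V$. At such points
\begin{equation}\label{eq_deriv}
N'(y;v+\tau m)=\partial_v\|y\|+a(y)\tau+\kappa(y)|\tau|\qquad\text{for every }v\in V,\ \tau\in\R.
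\end{equation}
In particular, $V$ is regular if and only if $\kappa=0$ a.e.

\begin{lem}\label{lem_m}
There is a unique vector $m=m(\nu)$ with $\langle\nu,m\rangle=1$ and
\begin{equation}\label{eq_moment}
\int_V e^{-\|y\|}a(y)\,y\,dy=0.
\end{equation}
It satisfies
\begin{equation}\label{eq_subgrad}
|\langle\nu',m(\nu)\rangle|\leq\theta(\nu')\qquad\text{for every }\nu'\in X^*.
\end{equation}
If $V$ is regular, then $\theta$ is differentiable at $\nu$ with gradient $m(\nu)$.
\end{lem}

\begin{proof}
Replacing $m$ by $m+v$, with $v\in V$, adds $\partial_v\|y\|$ to $a(y)$. After an integration by parts, this adds $n!\,v$ to the integral in \eqref{eq_moment}, which proves the first claim. Let $q\in X^*$ with $q(m)=0$. The map $y\mapsto y+q(y)m$ sends $\lambda_\nu$ to $\lambda_{\nu-q}$, hence
\[
\frac1{\theta(\nu-q)}=\frac1{n!}\int_Ve^{-\|y+q(y)m\|}dy,\qquad
\frac{d}{dt}\Big|_{t=0^+}\theta(\nu-tq)=\frac1{n!}\int_Ve^{-\|y\|}\kappa(y)|q(y)|\,dy.
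\]
By convexity $\theta(\nu-q)\geq1$, and \eqref{eq_subgrad} follows by homogeneity. If $\kappa=0$ a.e., the derivative above vanishes for every such $q$, which gives the last claim.
\end{proof}

Since $a$ is $0$-homogeneous, \eqref{eq_moment} remains true when $e^{-\|y\|}$ is replaced by any bounded compactly supported function of $\|y\|$.

Suppose that a saturated measure $\mu$ has a unique tangent $\mu_{V(x)}$ at $\mu$-a.e.\ $x$, and let $\nu(x)$ be a unit normal of $V(x)$. Then $S$ is $n$-rectifiable with approximate tangent planes $V(x)$, see \cite[Theorem 2.83]{afp}. Let $h$ be a unit normal of $V$ and let $p$ be the projection onto $V$ along a vector $u$ with $h(u)=1$. The area formula then reads
\begin{equation}\label{eq_area}
p_\#\bigl(|\langle\nu,u\rangle|\,\mu\bigr)=\#\bigl(S\cap p^{-1}(y)\bigr)\,dy.
\end{equation}

We end the section with the property on which the proof is based.

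\begin{defi}\label{def_stable}
Let $\fS$ be a blow-up family, $V$ a linear hyperplane with unit normal $h$, and $p$ a linear projection onto $V$. A measure $\mu$ has \emph{surplus at most $\sigma$} if
\[
\int\chi(y/R)\,d(p_\#\mu-dy)\leq\sigma R^n\qquad\text{for every }R\geq1.
\]
We call $p$ \emph{stable} for $\fS$ if for every $\eta>0$ there exists $\delta>0$ such that, whenever $\mu\in\fS$ is $\delta$-flat and has surplus at most $\sigma\geq0$, the following hold:
\begin{enumerate}
\item[(i)] $\int w\,d(p_\#\mu-dy)\geq-\eta\sigma\|w\|_{C^2}$ for every non-negative $w\in C^2_c(D_1)$;
\item[(ii)] if $\sigma=0$, then $\mu$ is a translate of $\mu_V$.
\end{enumerate}
\end{defi}

\section{Stable projections onto singular hyperplanes}\label{sec_sing}

In this section $V$ is a singular hyperplane with unit normal $h$, and $p$ is the projection onto $V$ along $m\ceq m(h)$. The functions $a,\kappa$ are those associated with $m$. We start by linearizing \eqref{eq_max} at $\mu_V$.

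\begin{lem}\label{lem_lin}
Let $b_k\to0$ be positive numbers and $\mu_k$ be saturated measures such that
\[
|h(x)|\leq b_k\max\{1,|px|\}\qquad\text{for every }x\in S_k.
\]
Put $\pi_k\ceq b_k^{-1}(p_\#\mu_k-dy)$.
\begin{enumerate}
\item[(i)] If $w_k\in C^2_c(D_1)$ are non-negative and bounded in $C^2$, then $\liminf_k\int w_k\,d\pi_k\geq0$.
\item[(ii)] If $\limsup_k\int\chi(y/R)\,d\pi_k\leq0$ for every $R\geq1$, then $\osc(h,S_k\cap p^{-1}(D_1))=o(b_k)$.
\end{enumerate}
\end{lem}

\begin{proof}
We may pass to subsequences. Let $M_k$ be the image of $\mu_k$ under $x\mapsto(px,h(x)/b_k)$ and assume $M_k\to M$ on $V\times\R$. By Lemma \ref{lem_flat} the first marginal of $M$ is $dy$. We disintegrate $M=M_y\,dy$ and define the locally bounded function $g(y)\ceq\int\tau\,dM_y(\tau)$.

\emph{Step 1: Averages of $\pi_k$.}\\
For $s\in(0,1)$ put
\[
\vp_s(x)\ceq c_*s^{-n}(1-\|x\|/s)_+^2,\qquad\dot\vp_s(x)\ceq2c_*s^{-n-1}(1-\|x\|/s)_+,
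\]
where $c_*$ is such that $\int_V\vp_s\,dy=1$. Let $f_{k,s}\ceq\vp_s*\pi_k$, the convolution being taken in $V$, and
\[
I_{k,s}(y,u)\ceq b_k^{-1}\int\bigl[\vp_s(px-y)-\vp_s(x-y-b_ku)\bigr]d\mu_k(x),\qquad y\in V,\ u\in X.
\]
By \eqref{eq_max},
\begin{equation}\label{eq_fI}
f_{k,s}(y)\leq I_{k,s}(y,u),\qquad\text{with equality if }y+b_ku\in S_k.
\end{equation}
For $y\in D_R$ and $k$ large, Lemma \ref{lem_flat} provides such a $u$ with $\|u\|\leq C_R$. Since $\vp_s$ is $Cs^{-n-1}$-Lipschitz, it follows that
\begin{equation}\label{eq_fbound}
|f_{k,s}|\leq C_R/s\quad\text{on }D_R,\qquad\text{whenever }b_k\leq s<1.
\end{equation}
We claim that, for $w\in C^2_c(D_R)$ and $b_k\leq s<1$,
\begin{equation}\label{eq_remainder}
\left|\int w\,d\pi_k-\int wf_{k,s}\,dy\right|\leq C_R\bigl(s+b_k^{1/2}\bigr)\|w\|_{C^2}.
\end{equation}
Assume $\|w\|_{C^2}=1$ and set $s_j\ceq4^{-j}s$, $w_0\ceq w$ and $w_{j+1}\ceq w_j-\vp_{s_j}*w_j$. These functions are supported in $D_{R+C}$. We have $\|w_j\|_{C^2}\leq2^j$ and, the kernels being even, $\|w_{j+1}\|_\infty\leq C2^js_j^2$. If $J$ is the last index with $s_J\geq b_k$, then
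\[
\int w\,d\pi_k=\sum_{j=0}^J\int w_jf_{k,s_j}\,dy+\int w_{J+1}\,d\pi_k.
\]
By \eqref{eq_fbound} the terms with $j\geq1$ contribute at most $C_R\sum_j2^js_j\leq C_Rs$. The last integral is bounded by $C_R2^Js_J^2/b_k\leq C_Rb_k^{1/2}$. This proves \eqref{eq_remainder}.

\emph{Step 2: The limit of the averages.}\\
Fix $s$ and define
\[
L_s(y)\ceq\int_V\dot\vp_s(v)a(v)g(y+v)\,dv,\qquad
K_s(y,\tau)\ceq\int_V\dot\vp_s(v)\kappa(v)\int|\tau'-\tau|\,dM_{y+v}(\tau')\,dv.
\]
We prove that
\begin{equation}\label{eq_Ilim}
I_{k,s}(y_k,u_k)\to L_s(y)+K_s(y,h(u))\qquad\text{if }y_k\to y,\ u_k\to u.
\end{equation}
Put $\Psi_k(v,z)\ceq b_k^{-1}[\vp_s(v)-\vp_s(v+b_kz)]$ for $v\in V$ and $z\in X$, so that
\[
I_{k,s}(y_k,u_k)=\int\Psi_k(y'-y_k,\tau m-u_k)\,dM_k(y',\tau).
\]
For $z$ in a bounded set, the functions $\Psi_k$ are uniformly bounded, vanish for large $|v|$, and are $C_s/b_k$-Lipschitz in $v$. By \eqref{eq_deriv}, for a.e.\ $v$ they converge, locally uniformly in $z$, to
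\[
\Psi(v,z)\ceq-\partial_{pz}\vp_s(v)+\dot\vp_s(v)\bigl(a(v)h(z)+\kappa(v)|h(z)|\bigr).
\]
Since $\Psi$ is only measurable in $v$, we regularize the measures. Given $\ve\in(0,1)$, translate $M_k$ by $-y_k$ and average it over all further translations by vectors of $D_{\ve b_k}$. The averaging changes the integral by $O(\ve)$, uniformly in $k$, and does not change the weak limit. Because $\mu_k(p^{-1}(D(y',\ve b_k)))\leq C_Rb_k^n$ for $y'\in D_R$, the first marginals of the averaged measures have locally bounded densities, uniformly in $k$. Dominated convergence thus allows us to replace $\Psi_k$ by $\Psi$. We can then pass to the limit by approximating $\nabla\vp_s$, $\dot\vp_sa$ and $\dot\vp_s\kappa$ in $L^1(V)$ by continuous functions. Finally we let $\ve\to0$. As $\nabla\vp_s$ and $\dot\vp_sa$ have integral zero on $V$, we obtain \eqref{eq_Ilim}.

Let $K_s(y)\ceq\min_\tau K_s(y,\tau)$. From \eqref{eq_fI} and \eqref{eq_Ilim} we deduce that $f_{k,s}\to L_s+K_s$ pointwise, and that
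\begin{equation}\label{eq_minimizer}
K_s(y,\tau)=K_s(y)\qquad\text{if }(px_k,h(x_k)/b_k)\to(y,\tau)\text{ with }x_k\in S_k.
\end{equation}
The moments of order zero and one of $\dot\vp_sa$ vanish, by oddness and \eqref{eq_moment}. Taylor's formula gives $|\int wL_s\,dy|\leq C_Rs\|w\|_{C^2}$ for $w\in C^2_c(D_R)$. Combining this with \eqref{eq_fbound} and \eqref{eq_remainder}, we find
\begin{equation}\label{eq_linfinal}
\int w\,d\pi_k\geq\int wK_s\,dy-\bigl(C_Rs+o(1)\bigr)\|w\|_{C^2}\qquad\text{as }k\to\infty,
\end{equation}
uniformly in $w\in C^2_c(D_R)$. Since $K_s\geq0$ and $s$ is arbitrary, (i) follows.

\emph{Step 3: Proof of \textup{(ii)}.}\\
By \eqref{eq_linfinal} and the assumption, $K_s\to0$ in $L^1_{\mathrm{loc}}$ as $s\to0$. Since $\dot\vp_s\kappa$ is even,
\[
\left|\int_V\dot\vp_s(v)\kappa(v)\frac vs\,g(y+v)\,dv\right|\leq C\inf_\tau\int_V\dot\vp_s(v)\kappa(v)|g(y+v)-\tau|\,dv\leq CK_s(y).
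\]
The integral on the left converges in the sense of distributions to $(\int_V\dot\vp_1\kappa\,v\otimes v\,dv)\nabla g$. This matrix is positive definite because $V$ is singular, so $g$ equals a constant $g_0$ a.e. Next, $\int|\tau'-g_0|\,dM_{y}(\tau')\leq2\int|\tau'-\tau|\,dM_y(\tau')$ for every $\tau$, while $\int_V\dot\vp_s\kappa\,dv=c/s$. The convergence $K_s\to0$ therefore forces $M_y$ to be the Dirac mass at $g_0$ for a.e.\ $y$. Hence $K_s(y,\tau)=c|\tau-g_0|/s$, and \eqref{eq_minimizer} shows that $h/b_k\to g_0$ uniformly on $S_k\cap p^{-1}(D_1)$.
\end{proof}

\begin{pro}\label{pro_singular}
If $V$ is singular, then $p$ is stable for every blow-up family.
\end{pro}

\begin{proof}
For a $\delta$-flat measure $\mu$ put
\[
b(\mu)\ceq\sup_{R\geq1}R^{-1}\osc(h,S\cap p^{-1}(D_R))\leq C\delta.
\]
If $\delta$ is small, $S$ meets $p^{-1}(D_1)$. After a translation along $m$, which does not affect $p_\#\mu$, we then have $|h|\leq b(\mu)\max\{1,|p(\cdot)|\}$ on $S$. If $b(\mu)=0$, then $\mu$ is a translate of $\mu_V$ by Lemma \ref{lem_plane}.

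We claim that there is $C_1$ such that, for small $\delta$, a surplus at most $\sigma$ implies $b(\mu)\leq C_1\sigma$. If not, there are measures $\mu_k$ with $0<b_k\ceq b(\mu_k)\to0$ and surplus at most $b_k/k$. Replace $\mu_k$ by $(\mu_k)_{0,R_k}$ for a suitable $R_k\geq1$, and translate along $m$. The new measures satisfy the assumptions of Lemma \ref{lem_lin}(ii) together with $\osc(h,S_k\cap p^{-1}(D_1))\geq b_k/2$, a contradiction.

The claim gives Definition \ref{def_stable}(ii). Moreover, Lemma \ref{lem_lin}(i) shows that, for $\delta$ small in terms of $\eta$,
\[
\int w\,d(p_\#\mu-dy)\geq-\eta C_1^{-1}b(\mu)\|w\|_{C^2}\geq-\eta\sigma\|w\|_{C^2}
\]
for every non-negative $w\in C^2_c(D_1)$.
\end{proof}

\section{Stationarity of saturated measures}\label{sec_stat}

In this section and in the next one, $\fS$ is a blow-up family such that
\begin{equation}\label{eq_reg}
\mu_V\in\fS\quad\Longrightarrow\quad V\text{ is regular}.
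\end{equation}
Observe that tangents of elements of $\fS$ at points of their support belong to $\fS$. We first check that the corners of the norm are invisible to the measures in $\fS$.

\begin{lem}\label{lem_noties}
Let $\mu\in\fS$. For $\mu$-a.e.\ $x$, the norm is differentiable at $x-x'$ for $\mu$-a.e.\ $x'$.
\end{lem}

\begin{proof}
At $\mu$-a.e.\ $x\in S$ the following holds: if $\lambda$ is a tangent at $x$ and $u\in\spt\lambda$, then $\lambda_{u,1}$ is also a tangent at $x$ (see \cite{pre} or \cite[Theorem 14.16]{mat95}). Fix such a point and a tangent $\lambda$. By \eqref{eq_max}, the Lipschitz function $\Phi(z)\ceq\int e^{-\|z-x'\|}d\mu(x')$ is constant on $S$. Its one-sided derivative
\[
\Phi'(x;u)=-\int e^{-\|x-x'\|}N'(x-x';u)\,d\mu(x')
\]
thus vanishes whenever $u$ lies in the support of a tangent at $x$. If $u\in\spt\lambda$, then $-u\in\spt\lambda_{u,1}$, and so $\Phi'(x;u)+\Phi'(x;-u)=0$. Since $N'(\cdot\,;u)+N'(\cdot\,;-u)\geq0$, we conclude that, for $\mu$-a.e.\ $x'$, all subgradients of the norm at $x-x'$ agree on $V\ceq\operatorname{span}(\spt\lambda)$.

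Suppose that there are two distinct subgradients at $x-x'$ for a set of $x'$ of positive measure. Then $V\neq X$. As $\lambda\ll\hau^n$, the space $V$ is a hyperplane, and $\mu_V=\lambda\in\fS$ by Lemma \ref{lem_plane}. The difference of the two subgradients has kernel $V$ and vanishes at $x-x'$, so $x-x'\in V$. Since $\mu\ll\hau^n$, this makes $V$ singular, contrary to \eqref{eq_reg}.
\end{proof}

We now differentiate \eqref{eq_max}. Related barycenter identities are used in \cite{dm}, and the blow-up analysis of the resulting divergence-free tensor follows the approach of De Philippis, De Rosa and Ghiraldin \cite{ddg}.

\begin{teo}\label{teo_stat}
Every $\mu\in\fS$ has, at $\mu$-a.e.\ $x$, a unique tangent, of the form $\mu_{V(x)}$. Let $\nu(x)$ be a unit normal of $V(x)$ and put $A(x)u\ceq u-\langle\nu(x),u\rangle\,m(\nu(x))$. Then
\begin{equation}\label{eq_stat}
\int\langle d\psi(x),A(x)u\rangle\,d\mu(x)=0
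\end{equation}
for every $u\in X$ and every $\psi\in C^1(X)$ whose support meets $S$ in a compact set.
\end{teo}

\begin{proof}
\emph{Step 1: Construction of a divergence-free tensor.}\\
Let $\xi$ be a Borel selection of the subdifferential of the norm. By \eqref{eq_max} and Lemma \ref{lem_noties}, for every $r>0$ and $\mu$-a.e.\ $x$ we have $\int e^{-\|x'-x\|/r}\xi(x'-x)\,d\mu(x')=0$. Moreover $\xi(x'-x)=-\xi(x-x')$ for almost every pair. Hence, for $\psi\in C^2_c(X)$,
\begin{equation}\label{eq_symm}
\iint e^{-\|x'-x\|/r}\langle\xi(x'-x),u\rangle\bigl(\psi(x')-\psi(x)\bigr)\,d\mu(x')\,d\mu(x)=0.
\end{equation}
For $x\in S$ define the linear map
\[
A_r(x)u\ceq\frac1{n!}\int e^{-\|v\|}\langle\xi(v),u\rangle\,v\,d\mu_{x,r}(v).
\]
These maps are uniformly bounded. They have trace $n$, because $\langle\xi(v),v\rangle=\|v\|$. Dividing \eqref{eq_symm} by $r^{n+1}$ and using Taylor's formula, we get $\int\langle d\psi,A_ru\rangle\,d\mu=O(r)$. Let $\bar A$ be a weak$^*$ limit of $A_r$ in $L^\infty(\mu)$ along a sequence $r\to0$. Then $\bar A$ has trace $n$ and, by approximation of the test functions, it satisfies \eqref{eq_stat}.

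\emph{Step 2: Identification of the tensor.}\\
Let $x\in S$ be a Lebesgue point of $\bar A$, let $\lambda$ be a tangent at $x$, and let $u$ belong to the range of $\bar A(x)$. Blowing up the equation shows that $\lambda$ is invariant under translations along $u$. Therefore the norm is differentiable in the direction $u$ at $\lambda$-a.e.\ point, and $\langle\xi(\cdot),u\rangle$ is continuous at such points. Along the radii defining $\lambda$, an integration by parts gives
\[
A_r(x)u\to-\frac1{n!}\int\partial_u\bigl(e^{-\|v\|}\bigr)\,v\,d\lambda(v)=u.
\]
Thus $A_r\bar A\to\bar A$ $\mu$-a.e., and so $\bar A^2=\bar A$. Being a projection of trace $n$, the map $\bar A(x)$ has a hyperplane $V(x)$ as its range. By Lemma \ref{lem_plane} the only tangent at $x$ is $\mu_{V(x)}$, and $V(x)$ is regular by \eqref{eq_reg}. Consequently $\xi$ is continuous $\mu_{V(x)}$-a.e., and \eqref{eq_moment} yields $A_r(x)m(\nu(x))\to0$. This proves that $\bar A=A$.
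\end{proof}

\section{Stable projections onto regular hyperplanes}\label{sec_reg}

We continue to assume \eqref{eq_reg}. The set
\[
\fN\ceq\{\nu\in X^*:\theta(\nu)=1,\ \mu_{\ker\nu}\in\fS\}
\]
is compact. It is nonempty by Theorem \ref{teo_stat}, as it contains the normals $\nu(x)$ of every $\mu\in\fS$. By Lemma \ref{lem_m} the convex function $\theta$ is differentiable at each point of $\fN$, so its gradient $m$ is continuous on $\fN$.

Fix a Euclidean norm $|\cdot|$ on $X^*$ and choose $h\in\fN$ with $|h|$ maximal. Put $V\ceq\ker h$ and $m_0\ceq m(h)$, and define $u_0\in X$ by $\langle\nu,u_0\rangle=\nu\cdot h/|h|^2$. We use two projections onto $V$:
\[
px\ceq x-h(x)m_0,\qquad Px\ceq x-h(x)u_0.
\]
Our aim is to show that $P$ is stable. For $\mu\in\fS$ define the \emph{tilt} $\tilt(x)\ceq\min_\pm|\nu(x)\pm h|$. The maximality of $|h|$ gives $1-|\langle\nu,u_0\rangle|\geq\tilt^2/(2|h|^2)$, so \eqref{eq_area} implies
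\begin{equation}\label{eq_budget}
P_\#\mu-dy\geq c\,P_\#(\tilt^2\mu)-\mathbf 1_{V\setminus P(S)}\,dy.
\end{equation}
To estimate the last term we work with $p$ and with the quantity
\[
\Delta(x)\ceq\langle h,A(x)m_0\rangle=1-\langle\nu(x),m_0\rangle\langle h,m(\nu(x))\rangle.
\]
Both $\Delta$ and $Am_0$ are continuous functions of $\nu\in\fN$ which vanish at $\pm h$, and $\Delta\geq0$ by \eqref{eq_subgrad}. If $\Delta=0$, then $|\langle\nu,m_0\rangle|=1$, so that one of $\pm m_0$ is a subgradient of $\theta$ at $\nu$. Hence
\begin{equation}\label{eq_Delta}
\Delta=0\quad\Longrightarrow\quad m(\nu)=\pm m_0.
\end{equation}

Let $L_0\ceq\max\{|\langle\nu,u\rangle|:\theta(\nu)\leq1,\ u\in V,\ |u|\leq1\}$ and $L\ceq2L_0+1$. Given $\mu\in\fS$, put $\rho\ceq p_\#\mu$ and call the pair $(y,r)$ \emph{tame} if
\[
\osc\bigl(h,S\cap p^{-1}(D(y,r))\bigr)\leq Lr\qquad\text{and}\qquad\tfrac12|D_r|\leq\rho(D(y,r))\leq\tfrac32|D_r|.
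\]
Let $t(y)$ be the supremum of the radii $r$ for which $(y,r)$ is not tame, with $\sup\emptyset\ceq0$. The next lemma says that tameness can only be lost where $\Delta$ is not small.

\begin{lem}\label{lem_tame}
There exist $K\geq1$ and $c_0>0$ such that, if $\mu\in\fS$ and $0<t(y)<\infty$, then
\[
\mu\bigl(\{\Delta\geq c_0\}\cap p^{-1}(D(y,Kt(y)))\bigr)\geq c_0t(y)^n.
\]
\end{lem}

\begin{proof}
Let $\mu_j$ be a counterexample with $K=j$ and $c_0=1/j$. We may assume that $y=0$, that $t(0)=1$ and, after a translation along $m_0$, that $|h(x)|\leq L\max\{2,|px|\}$ on $S_j$. There are radii $r_j\to1$ such that $(0,r_j)$ is not tame for $\mu_j$. Along a subsequence, $\mu_j\to\mu\in\fS$ and $p_\#\mu_j\to\rho\ceq p_\#\mu$.

By \eqref{eq_Delta} we can choose the signs of the normals $\nu_j$ so that $\int_B\|m(\nu_j)-m_0\|\,d\mu_j\to0$ for every ball $B$. Along a further subsequence, $\nu_j\mu_j\to\bar\nu\mu$ with $\theta(\bar\nu)\leq1$ and $\langle\bar\nu,m_0\rangle=1$; thus $\theta(\bar\nu)=1$. Passing to the limit in \eqref{eq_stat}, we get
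\begin{equation}\label{eq_limstat}
\int\bigl\langle d\psi,u-\langle\bar\nu,u\rangle m_0\bigr\rangle\,d\mu=0.
\end{equation}
Testing with functions of $px$ shows that $\rho=\alpha\,dy$ for a constant $\alpha$, and $\alpha\in[\frac12,\frac32]$ by tameness. Blowing up \eqref{eq_limstat} at Lebesgue points of $\bar\nu$ shows that $\bar\nu(x)$ is a unit normal of the tangent plane $V(x)$ of $\mu$. By \eqref{eq_area}, $\alpha$ is the number of points of $S$ above a.e.\ $y$, so $\alpha=1$.

Hence $\mu$ is the image of $dy$ under $y\mapsto y+g(y)m_0$ for a locally bounded function $g$. Testing \eqref{eq_limstat} with $h(x)\phi(px)$ and $u\in V$ gives $\partial_ug=-\langle\bar\nu,u\rangle$ in the sense of distributions. So $S$ is an $L_0$-Lipschitz graph and $\rho=dy$. But then $(0,r_j)$ is tame for large $j$, a contradiction.
\end{proof}

We deduce a Lipschitz approximation of the kind familiar from the regularity theory of varifolds \cite{all}. For $\mu\in\fS$ set
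\[
\fW\ceq\{x\in S:px\in D_{10},\ \Delta(x)\geq c_0\},\qquad\omega\ceq p_\#(\mu\res\fW),\qquad T\ceq\int_{p^{-1}(D_{10})}\tilt^2\,d\mu.
\]

\begin{lem}\label{lem_approx}
Let $\mu\in\fS$ be $\delta$-flat, with $\delta$ small. There exist an $L$-Lipschitz function $g\colon V\to\R$ and a Borel partition $D_8=\Gamma\cup\Omega$ such that:
\begin{enumerate}
\item[(i)] if $y\in\Gamma$, then $y+g(y)m_0\in S\setminus\fW$ and $|h(x)-g(y)|\leq L|px-y|$ for every $x\in S$;
\item[(ii)] $\rho(\Omega)+|\Omega|\leq CT$;
\item[(iii)] $|D_1\setminus P(S)|\leq C\omega(D_3)$.
\end{enumerate}
Moreover $T\to0$ as $\delta\to0$, uniformly in $\mu$.
\end{lem}

\begin{proof}
The tilt is bounded below on $\fW$, so $\omega(V)\leq CT$. Testing \eqref{eq_stat} with $u=m_0$ and $\psi(x)=h(x)\chi(px/10)$ also gives $\omega(V)\leq C\delta$.

Lemma \ref{lem_flat}, applied to the measures $\mu_{y,r}$, shows that $\sup_{D_8}t\to0$ as $\delta\to0$. We assume $Kt<1$ on $D_8$. The set $\Omega_0\ceq\{y\in D_8:t(y)>0\}$ is open. Apply the $5r$-covering theorem to the discs $D(y,Kt(y))$, $y\in\Omega_0$. Since $(y,5Kt(y))$ is tame, Lemma \ref{lem_tame} gives
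\[
\rho(\Omega_0)+|\Omega_0|\leq C\omega(V),\qquad|\Omega_0\cap D_2|\leq C\omega(D_3).
\]
Above each $y\in D_8\setminus\Omega_0$ there is exactly one point $y+g(y)m_0$ of $S$, and tameness gives the inequality in (i). Extend $g$ to an $L$-Lipschitz function with $|g|\leq C\delta$. Let $\Omega$ be the union of $\Omega_0$ and of the set of $y\in D_8\setminus\Omega_0$ with $y+g(y)m_0\in\fW$. Then (i) holds, and (ii) follows from \eqref{eq_area}.

The Lipschitz map $y\mapsto P(y+g(y)m_0)$ is $C\delta$-close to the identity. By Brouwer's theorem, the image of $D_2$ contains $D_1$. Hence $D_1\setminus P(S)$ lies in the image of $\Omega_0\cap D_2$, which proves (iii).

Finally, (iii) applied to $\mu_{0,11}$ gives $|D_{11}\setminus P(S)|\leq C\delta$. We also have $P_\#\mu(D_{11})\to|D_{11}|$ as $\delta\to0$, and $S\cap p^{-1}(D_{10})\subset P^{-1}(D_{11})$. So $T\to0$ by \eqref{eq_budget}.
\end{proof}

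The bound $\omega(D_3)\leq CT$ is not enough to control the last term in \eqref{eq_budget}. The main estimate of this section replaces $C$ by an arbitrarily small constant.

\begin{pro}\label{pro_holes}
For every $\eta>0$ there exists $\delta>0$ such that $\omega(D_3)\leq\eta T$ for every $\delta$-flat $\mu\in\fS$.
\end{pro}

\begin{proof}
We may assume $T>0$. Let $g,\Gamma,\Omega$ be as in Lemma \ref{lem_approx}, and orient the normals so that $J(x)\ceq\langle\nu(x),m_0\rangle\geq0$. Above $\Gamma$ the set $S$ coincides with the graph of $g$. Hence, almost everywhere above $\Gamma$,
\begin{equation}\label{eq_graph}
\nu(x)=J(x)\bigl(h-dg(px)\circ p\bigr),\qquad J\geq c,\qquad|\nabla g(px)|\leq C\tilt(x),
\end{equation}
and $p_\#(J\mu)=dy$ on $\Gamma$. In particular $\int_{D_8}|\nabla g|^2dy\leq CT$. We fix a small $\lambda\in(0,2^{-n-1})$ and then take $\delta$, and hence $T$, small in terms of $\lambda$. The constants $C$ do not depend on $\lambda$, and $o_\lambda$ denotes a function of $\lambda$ alone which tends to zero with $\lambda$.

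\emph{Step 1: A Calder\'on--Zygmund decomposition.}\\
The measure
\[
\tau\ceq p_\#(\tilt^2\mu)\res D_8+(\rho+dy)\res\Omega
\]
has mass at most $CT$. Let $\fF$ be the family of maximal dyadic cubes $Q\subset V$ with $\tau(Q)>\lambda|Q|$, and let $\ell(Q)$ denote the side length. Then $\sum_\fF|Q|\leq CT/\lambda$. Outside $\bigcup\fF$ we have $\tau\leq\lambda\,dy$, whereas $\tau\geq dy$ on $\Omega$. Thus $\Omega\setminus\bigcup\fF$ is Lebesgue-null, hence $\tau$-null, and $\omega\res D_3$ is concentrated on $\bigcup\fF$.

Let $t$ be a small dyadic number and let $Z_t$ be the union of the cubes of $\fF$ with $\ell(Q)>t$. We call \emph{free} the dyadic cubes of side $t$ which are not contained in $Z_t$. Looking at its parent, we see that a free cube $Q\subset D_8$ satisfies
\begin{equation}\label{eq_free}
\tau(Q)\leq2^n\lambda t^n,\qquad Q\cap\Gamma\neq\emptyset,\qquad\rho(Q)\leq Ct^n,\qquad\int_Q|\nabla g|^2dy\leq C\lambda t^n.
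\end{equation}
Let $\Sigma_t$ be the union of the free cubes at distance at most $20\sqrt n\,t$ from $Z_t$. Then
\begin{equation}\label{eq_beta}
\rho(\Sigma_t\cap D_7)\leq C\beta(t),\qquad\text{where }\beta(t)\ceq\sum_{Q\in\fF,\ \ell(Q)>t}t\,\ell(Q)^{n-1}.
\end{equation}
Summing a geometric series, we get $\sum_{t\text{ dyadic}}\beta(t)\leq CT/\lambda$.

\emph{Step 2: Comparison with translates.}\\
Choose smooth functions $\zeta_0,\zeta_1\colon V\to[0,1]$ as follows. The function $\zeta_0$ is fixed, equals $1$ on $D_4$ and is supported in $D_5$. The function $\zeta_1$ vanishes within distance $5\sqrt n\,t$ of $Z_t$, equals $1$ beyond distance $10\sqrt n\,t$, and $|\nabla\zeta_1|\leq C/t$. Let $\phi_t$ be a smooth even probability density supported in $D_{2\sqrt nt}$, with $\phi_t\leq Ct^{-n}$ everywhere and $\phi_t\geq ct^{-n}$ on $D_{\sqrt nt}$. Put
\[
\zeta\ceq\zeta_0\zeta_1,\qquad W(y,y')\ceq\zeta\Bigl(\frac{y+y'}2\Bigr)\phi_t(y'-y).
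\]
The kernel $W$ is symmetric, and on its support both $y$ and $y'$ lie in free cubes contained in $D_6$. Given $\ve\in(0,1)$, let $G\in C^1(\R)$ be odd, with $0\leq G'\leq1$, $G'=0$ on $[-\ve t,\ve t]$ and $G'=1$ outside $[-2\ve t,2\ve t]$. We test \eqref{eq_stat} with $u=m_0$ and with the $C^1$ function
\[
\psi(x)\ceq\int W(px,y')\,G\bigl(h(x)-g(y')\bigr)dy'=\int\zeta\Bigl(px+\frac z2\Bigr)\phi_t(z)\,G\bigl(h(x)-g(px+z)\bigr)dz.
\]
Differentiating the second expression, we obtain
\begin{equation}\label{eq_doubling}
\iint W\,G'\,\mathcal E(x,y')\,dy'd\mu(x)\leq C\iint\Bigl|\nabla\zeta\Bigl(\frac{px+y'}2\Bigr)\Bigr|\phi_t(y'-px)\,|G|\,dy'd\mu(x).
\end{equation}
Here $W=W(px,y')$, the functions $G$ and $G'$ are evaluated at $h(x)-g(y')$, and
\[
\mathcal E(x,y')\ceq\bigl\langle h-dg(y')\circ p,\,A(x)m_0\bigr\rangle.
\]

We first bound the right-hand side. By \eqref{eq_free} and Lemma \ref{lem_approx}(i), $|G|\leq Ct$ wherever the integrand is nonzero. The term containing $\nabla\zeta_1$ is therefore at most $C\beta(t)$, and the term containing $\nabla\zeta_0$ is at most $Ct$. The latter is also at most $Ct\ve^{-2}T$. Indeed, $\rho(\Omega)\leq CT$, while for $y=px\in\Gamma$ only pairs with $|g(y)-g(y')|>\ve t$ contribute, and
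\[
\int_{D_6}\int\phi_t(y'-y)|g(y)-g(y')|^2dy'dy\leq Ct^2\int_{D_8}|\nabla g|^2dy\leq Ct^2T.
\]

We split the left-hand side of \eqref{eq_doubling} into three parts. If $px,y'\in\Gamma$, write $x'=y'+g(y')m_0$. By \eqref{eq_graph} and \eqref{eq_subgrad},
\[
\mathcal E(x,y')\,dy'=\bigl[J(x')-J(x)\langle\nu(x'),m(\nu(x))\rangle\bigr]d\mu(x')\geq\bigl[J(x')-J(x)\bigr]d\mu(x').
\]
The weight $WG'$ is non-negative and symmetric in $(x,x')$, so these pairs give a non-negative contribution.

If $px\in\Gamma$ and $y'\in\Omega$, we use the continuity of $Am_0$ on $\fN$. For every $\eta'>0$ it gives $|\mathcal E|\leq\eta'+C(\eta')\tilt(x)^2$. By \eqref{eq_free} we get $\int W|\mathcal E|\,d\mu(x)\leq o_\lambda$ for a.e.\ $y'$. These pairs thus contribute at least $-o_\lambda T$.

If $px\in\Omega$, we use $\mathcal E\geq\Delta(x)-C|\nabla g(y')|$, together with $\int W|\nabla g(y')|\,dy'\leq C\lambda^{1/2}$ and $\rho(\Omega)\leq CT$. Recall that all points of $\fW$ above $D_8$ are of this last kind. Altogether,
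\begin{equation}\label{eq_off}
\int_\fW\int W\,G'\,dy'\,d\mu(x)\leq o_\lambda T+C\beta(t)+Ct\min\{1,\ve^{-2}T\}.
\end{equation}

\emph{Step 3: The estimate at one scale.}\\
Let $Q$ be a free cube which meets $D_3$ and is not contained in $\Sigma_t$, and let $g_Q$ be a median of $g$ on $Q$. If $px\in Q$ and $|h(x)-g_Q|>2\ve t$, then $G'=1$ for at least half of the points $y'\in Q$, so $\int WG'dy'\geq c$.

The remaining points lie in a thin slab. Take a non-decreasing $H\in C^1(\R)$ with $|H|\leq3\ve t$ and $H'=1$ on $[g_Q-2\ve t,g_Q+2\ve t]$. Take also a cutoff $\zeta_Q\geq0$ which equals $1$ on $Q$, is supported in $3Q$ and has gradient at most $C/t$. Testing \eqref{eq_stat} with $\zeta_Q(px)H(h(x))$ and $u=m_0$ gives
\[
c_0\,\mu\bigl(\fW\cap p^{-1}(Q)\cap\{|h-g_Q|\leq2\ve t\}\bigr)\leq C\ve\rho(3Q)\leq C\ve|Q|,
\]
since the neighbours of $Q$ are free. Together with \eqref{eq_beta} and \eqref{eq_off}, this shows that every union $U$ of free cubes of side $t$ satisfies
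\begin{equation}\label{eq_onescale}
\omega(U\cap D_3)\leq o_\lambda T+C\beta(t)+Ct\min\{1,\ve^{-2}T\}+C\ve|U\cap D_4|.
\end{equation}

\emph{Step 4: Choice of the scales and conclusion.}\\
The point is that a bounded number of scales suffices. Let $\gamma\ceq1/(24n^2)$ and $I\ceq48n^2$. Since $\sum_t\beta(t)\leq CT/\lambda$, for $i=0,\dots,I$ we can choose a dyadic number $t_i$ with
\[
T^{\frac1{2n}+(i+1)\gamma}\leq t_i\leq T^{\frac1{2n}+i\gamma},\qquad\beta(t_i)\leq\frac{CT}{\lambda|\log T|}.
\]
For small $T$, every cube of $\fF$ has side at most $(CT/\lambda)^{1/n}\leq t_0$.

For $i<I$, let $U_i$ be the union of the dyadic cubes of side $t_i$ which contain some $Q\in\fF$ with $t_{i+1}<\ell(Q)\leq t_i$. These cubes are free, and $|U_i|\leq CT^{1-2n\gamma}/\lambda$. We apply \eqref{eq_onescale} to $U_i$ with $\ve=T^{3n\gamma}$. Its last two terms are then at most $CT^{1+1/(4n)}$ and $CT^{1+n\gamma}/\lambda$.

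Let $U_I$ be the union of all free cubes of side $t_I\leq T^2$. Here we take $\ve=T^2$, and the last two terms are at most $CT^2$. The sets $U_0,\dots,U_I$ cover $\bigcup\fF$, so
\[
\omega(D_3)\leq(I+1)\Bigl(o_\lambda+\frac C{\lambda|\log T|}\Bigr)T.
\]
It remains to choose first $\lambda$ and then $\delta$ sufficiently small.
\end{proof}

\begin{pro}\label{pro_regular}
Under assumption \eqref{eq_reg}, the projection $P$ is stable for $\fS$.
\end{pro}

\begin{proof}
Let $\eta$ be small, let $\delta$ be given by Proposition \ref{pro_holes}, and let $\mu\in\fS$ be $\delta$-flat with surplus at most $\sigma$. For $R\geq1$ put
\[
\mathfrak h(R)\ceq R^{-n}|D_R\setminus P(S)|,\qquad\mathfrak t(R)\ceq R^{-n}\int_{P^{-1}(D_R)}\tilt^2\,d\mu.
\]
Both functions are bounded. Lemma \ref{lem_approx}(iii) and Proposition \ref{pro_holes}, applied to $\mu_{0,R}$, give $\mathfrak h(R)\leq C\eta\,\mathfrak t(11R)$. Integrating $\chi(\cdot/R)$ against \eqref{eq_budget} gives $c\,\mathfrak t(R)\leq\sigma+2^n\mathfrak h(2R)$. Taking suprema over $R\geq1$, we obtain
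\[
\sup\mathfrak t\leq C\sigma,\qquad\mathfrak h(1)\leq C\eta\sigma.
\]
The second bound and \eqref{eq_budget} yield Definition \ref{def_stable}(i), with $C\eta$ in place of $\eta$. If $\sigma=0$, then $\nu=\pm h$ $\mu$-a.e. By \eqref{eq_stat} the measure $\mu$ is invariant along $V$, and Lemma \ref{lem_plane} gives Definition \ref{def_stable}(ii).
\end{proof}

\section{Rectifiability of sets with density close to one}\label{sec_main}

Propositions \ref{pro_singular} and \ref{pro_regular} together prove the following.

\begin{teo}\label{teo_stable}
For every blow-up family $\fS$ there exist a linear hyperplane $V$ with $\mu_V\in\fS$ and a projection onto $V$ which is stable for $\fS$.
\end{teo}

We apply this result to limits of purely unrectifiable sets.

\begin{defi}\label{def_adm}
Let $\mu_j$ be Radon measures on $X$ and $F_j$ be compact purely $n$-unrectifiable sets with $\hau^n(F_j)<\infty$. The sequence $(\mu_j,F_j)$ is \emph{admissible} if, for all $R,\ve>0$ and all sufficiently large $j$:
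\begin{enumerate}
\item[(i)] $\mu_j(B(x,r))\geq(1-\ve)r^n$ and $\mu_j(B(z,r))\leq(1+\ve)r^n$ whenever $x\in F_j$, $0<r\leq R$ and $z\in B(x,r)$;
\item[(ii)] $\mu_j(B(0,R)\setminus F_j)\leq\ve$.
\end{enumerate}
\end{defi}

\begin{pro}\label{pro_none}
No admissible sequence has a nonzero weak limit.
\end{pro}

\begin{proof}
Suppose that the family $\fS$ of nonzero weak limits of admissible sequences is nonempty. If $\mu_j\to\mu\in\fS$ along such a sequence, then Definition \ref{def_adm} shows that $F_j\to\spt\mu$ locally in the Hausdorff sense and that $\mu$ is saturated. A diagonal argument then shows that $\fS$ is a blow-up family.

Take $V$ and a stable projection $p$ from Theorem \ref{teo_stable}. Let $h$ be a unit normal of $V$ and let $(\mu_j,F_j)$ be an admissible sequence converging to $\mu_V$. By the Besicovitch--Federer theorem \cite[Theorem 18.1]{mat95}, the projection of $F_j$ along almost every direction is null. Linear maps tending to the identity preserve admissibility, so we may assume that
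\begin{equation}\label{eq_null}
|p(F_j)|=0\qquad\text{for every }j.
\end{equation}

\emph{Step 1: Parameters and stopping radii.}\\
Let $\eta>0$ be a small constant depending only on $n$, to be fixed at the end, and let $\delta\leq\delta_0$ correspond to it in Definition \ref{def_stable}. Choose $\delta'>0$ with $\delta'\max\{1,|px|\}\leq\delta(1+\|x\|)$ on $X$. By compactness, Lemma \ref{lem_flat} and Definition \ref{def_stable}(ii), there exists $\sigma>0$ such that every $\delta$-flat $\mu\in\fS$ with surplus at most $\sigma$ satisfies
\begin{equation}\label{eq_sigma}
S\cap p^{-1}(D_{1/4})\neq\emptyset,\qquad\osc(h,S\cap p^{-1}(D_1))\leq\delta'/4.
\end{equation}

Fix a ball $B=B(0,R_0)$ containing $\overline{D_5}$ in its interior, and put
\[
F_j'\ceq F_j\cap B,\qquad\rho_j\ceq p_\#(\mu_j\res F_j'),\qquad\tau_j\ceq p_\#(\mu_j\res(B\setminus F_j)),\qquad\alpha_j\ceq\tau_j(V)^{1/2}+1/j.
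\]
Then $\rho_j\to dy$ on $D_5$, $\sup_{F_j'}|h|\to0$ and $\alpha_j\to0$. For $y\in D_3$ and $0<r\leq1$, call the pair $(y,r)$ \emph{good} if
\begin{enumerate}
\item[(a)] the set $F_j'\cap p^{-1}(D(y,r))$ is nonempty, and the oscillation of $h$ on it is at most $\delta'r$;
\item[(b)] $\int\chi((\cdot-y)/r)\,d(\rho_j-dy)\leq\sigma r^n$;
\item[(c)] $\tau_j(D(y,r))\leq\alpha_jr^n$.
\end{enumerate}
Let $d_j(y)$ be the supremum of the radii $r\leq1$ for which $(y,r)$ is not good, with $\sup\emptyset\ceq0$. We have $\sup_{D_3}d_j\to0$. By (a) and \eqref{eq_null}, $d_j>0$ a.e.\ in $D_3$.

\emph{Step 2: Blow-ups at good scales.}\\
Let $y_j\in D_3$ and $r_j\to0$ be such that $(y_j,r)$ is good for every $r\in[r_j,1]$. Choose $z_j\in p^{-1}(y_j)$ at the same height $h$ as some point of $F_j'$ above $D(y_j,r_j)$. By (c), the sequence $((\mu_j)_{z_j,r_j},(F_j-z_j)/r_j)$ is admissible. By (a), the part of $(F_j'-z_j)/r_j$ above $D_{1/r_j}$ lies in $\{|h|\leq\delta'\max\{1,|p(\cdot)|\}\}$ and meets $p^{-1}(D_1)$. Hence a subsequence converges to a $\delta$-flat measure $\mu\in\fS$, and $(\rho_j)_{y_j,r_j}\to p_\#\mu$. By (b), $\mu$ has surplus at most $\sigma$.

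Arguing by contradiction, and using \eqref{eq_sigma} and Definition \ref{def_stable}(i), we draw the following conclusion. If $j$ is large, $r$ is small and $(y,r')$ is good for every $r'\in[r,1]$, then $(y,r/2)$ satisfies (a), and
\begin{equation}\label{eq_local}
\int w((\cdot-y)/r)\,d(\rho_j-dy)\geq-2\eta\sigma r^n\|w\|_{C^2}\qquad\text{for every }0\leq w\in C^2_c(D_1).
\end{equation}

\emph{Step 3: Discs with a definite surplus.}\\
Fix a large $j$. For each $y\in D_3$ with $d_j(y)>0$, pick $t_y\in(d_j(y)/2,d_j(y)]$ such that $(y,t_y)$ is not good. Step 2, with $r=2t_y$, shows that $(y,t_y)$ satisfies (a). It therefore violates (b) or (c). By the $5r$-covering theorem there is a countable family of such pairs $(y_i,t_i)$ for which the discs $D(y_i,10t_i)$ are disjoint and the discs $D(y_i,50t_i)$ cover almost all of $D_3$.

The indices violating (c) satisfy $\sum t_i^n\leq\tau_j(V)/\alpha_j\leq\alpha_j$. Let $\mathcal I$ be the set of indices with $y_i\in D_1$ which violate (b), and put $\chi_i\ceq\chi((\cdot-y_i)/t_i)$. Since the discs $D(y_i,50t_i)$ with $y_i\in D_1$ cover almost all of $D_{1/2}$, for large $j$ we have
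\begin{equation}\label{eq_gain}
\sum_{i\in\mathcal I}\int\chi_i\,d(\rho_j-dy)\geq\sigma\sum_{i\in\mathcal I}t_i^n\geq c_n\sigma,
\end{equation}
where $c_n>0$ depends only on $n$.

\emph{Step 4: The remaining region and conclusion.}\\
Fix $\zeta\in C_c^\infty(D_3)$ with $0\leq\zeta\leq1$ and $\zeta=1$ on $D_2$, and define
\[
f\ceq\zeta-\sum_{i\in\mathcal I}\chi_i\geq0,\qquad s(y)\ceq\inf_i\,(t_i+|y-y_i|),
\]
the infimum being taken over all indices. The function $s$ is $1$-Lipschitz and $s\leq51\sup d_j$ on $D_3$. Since every $(y_i,t_i)$ satisfies (a), the set $\{s=0\}$ is contained in $p(F_j')$. It is thus Lebesgue-null, and the integral of $f$ over it with respect to $\rho_j-dy$ is non-negative.

By disjointness, $t_i\leq s\leq3t_i$ on $D(y_i,2t_i)$. Hence $f$ is smooth on $\{s>0\}$, with $|\nabla^kf|\leq C_ns^{-k}$ for $k\leq2$. Take a Whitney partition of unity $(\phi_l)$ on $\{s>0\}$ subordinate to discs $D(z_l,s_l/10)$ of bounded overlap, where $s_l\ceq s(z_l)$ and $|\nabla^k\phi_l|\leq C_ns_l^{-k}$. Only the discs meeting $D_3$ matter. For these, $s_l$ is uniformly small and $\sum_ls_l^n\leq C_n$.

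For each such $l$ choose $i$ with $t_i+|z_l-y_i|\leq2s_l$. Then $f\phi_l$ is supported in $D(y_i,4s_l)$, and $(y_i,r)$ is good for every $r\in[4s_l,1]$, because $4s_l\geq2t_i>d_j(y_i)$. By \eqref{eq_local},
\[
\int f\phi_l\,d(\rho_j-dy)\geq-C_n\eta\sigma s_l^n.
\]
Summing over $l$ and adding \eqref{eq_gain}, we obtain
\[
\int\zeta\,d(\rho_j-dy)\geq(c_n-C_n\eta)\sigma
\]
for all large $j$. The left-hand side tends to zero, so the choice $\eta<c_n/C_n$ gives a contradiction.
\end{proof}

We can now prove the two theorems stated in the introduction.

\begin{proof}[Proof of Theorem \ref{teo_intromeas}]
Suppose that no $\ve_n$ works. Then there are non-rectifiable measures $\mu_j$ on normed spaces $X_j$ which satisfy \eqref{eq_hyp} with constants $\eta_j\to0$ in place of $\ve_n$. Along a subsequence, $X_j$ converges in the Banach--Mazur distance to a normed space $X$. After changing the sequence $\eta_j\to0$, we may therefore assume $X_j=X$.

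By \eqref{eq_hyp}, $\mu_j\ll\hau^n$ and $\mu_j$ is concentrated on a set of $\sigma$-finite $\hau^n$-measure. So $\mu_j$ gives positive mass to a purely $n$-unrectifiable set. We restrict this set to a part on which $\Theta_*$ is almost constant, apply Egorov's theorem, and multiply $\mu_j$ by a constant. In this way we find a compact purely $n$-unrectifiable set $F_j$ with $\mu_j(F_j)>0$, and a radius $R_j>0$, such that Definition \ref{def_adm}(i) holds with $R=R_j$ and with a value of $\ve$ tending to zero as $j\to\infty$. In particular $\hau^n(F_j)<\infty$.

Let $x_j\in F_j$ be a point of $\mu_j$-density one of $F_j$. Choose $r_j\leq R_j/j$ so small that $\mu_j(B(x_j,jr_j)\setminus F_j)\leq r_j^n/j$. The sequence $((\mu_j)_{x_j,r_j},(F_j-x_j)/r_j)$ is admissible, and a subsequence has a nonzero weak limit. This contradicts Proposition \ref{pro_none}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{teo_introsets}]
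The implication (i)$\Rightarrow$(ii) is Kirchheim's theorem \cite{kir}, and (ii)$\Rightarrow$(iii) is trivial. For $\mu\ceq\hau^n\res E$, the upper density theorem for Hausdorff measure \cite[2.10.18]{fed} gives $\Theta^\sharp(\mu,x)\leq2^n$ for $\mu$-a.e.\ $x$. Hence (iii) implies \eqref{eq_hyp}, and Theorem \ref{teo_intromeas} gives (i).
\end{proof}

\end{document}
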